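\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Lb}{\mathcal{L}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Zs}{\mathcal{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}

\title[Frame surgery and nuclear dimension]{Frame surgery and the nuclear dimension of principal groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the (twisted) $C^*$-algebra of a second countable, amenable,
principal \'etale groupoid over a $d$-dimensional space has nuclear dimension
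at most $2d+1$. In particular, every free amenable action of a countable group
on a finite-dimensional space has a crossed product of finite nuclear
dimension. The proof glues local bases into a frame and stores the frame
coefficients in disjoint copies of the patches.
\end{abstract}

\maketitle

\section{Introduction and overview}
The nuclear dimension of a $C^*$-algebra, introduced by Winter and Zacharias
\cite{WZ}, counts the finite-dimensional pieces that have to be superposed in
order to approximate the identity map. Its finiteness is the regularity
hypothesis in the classification of simple nuclear $C^*$-algebras, and much
work has gone into verifying it for algebras of dynamical origin. For a free
action of a countable group $\Gamma$ on a space $X$, two restrictions are
needed. The action must be amenable, since otherwise $C_0(X)\rtimes_r\Gamma$ is
not nuclear. The size of $X$ must also be limited, since there are
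infinite-dimensional counterexamples already for $\Gamma=\bZ$ \cite{GK}. The
problem treated here is whether amenability and finite covering dimension are
enough, whatever the group.

We show that they are, and that the group has no influence on the bound. Our
main result (Theorem \ref{th_main}) is the inequality
\[
\dimnuc C^*_r(G;\Lb)\leq 2\dim X+1,
\]
for every second countable, amenable, principal \'etale groupoid $G$ with unit
space $X$, and every twist $\Lb$. Neither minimality nor compactness is
assumed. Equivalently, a separable nuclear $C^*$-algebra that has a diagonal
with $d$-dimensional spectrum has nuclear dimension at most $2d+1$. For totally
disconnected $X$ the bound is optimal and needs no countability assumption.

Toms and Winter obtained the bound $2d+1$ for minimal actions of $\bZ$
\cite{TW}. Bounds depending on the group followed for free actions of $\bZ^m$
\cite{Sz} and of finitely generated nilpotent groups \cite{SWZ}. Guentner,
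Willett and Yu \cite{GWY} proved the bound $(n+1)(d+1)-1$ for principal
groupoids of dynamic asymptotic dimension $n$; see \cite{CDGHV,BoLi} for twists
and \cite{CJMST} for many actions with $n<\infty$. For a free action on a
compact space, $n$ is at least the asymptotic dimension of the group, which may
be infinite.

The closest results are two recent ones. Glasner and Liu \cite{GL} proved a
comparison theorem for amenable groups, and deduced that their free minimal
actions on finite-dimensional compact metrizable spaces have crossed products
of nuclear dimension at most one. Guo, Li, Zhang and Zhu \cite{GLZZ} proved
that uniform Roe algebras of spaces with property A have nuclear dimension at
most one. Both cases are covered by our hypotheses, which also allow
nonamenable groups, non-minimal systems and twists. We mention also the preprint
\cite{OAI}, according to which separable nuclear $\Zs$-stable algebras have
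nuclear dimension at most one. The algebras considered here may have elementary
ideals or quotients, and then they are not $\Zs$-stable.

The method resembles the frame surgery of Romero \cite{Rom}. There, portions
of several localized frames are taken with wide overlaps and joined by a
partition of unity, and the function space becomes a retract of a direct sum
of local coefficient spaces. We perform a similar operation on the orbits of $G$,
starting from orthonormal bases of finite patches. The resulting analysis
operator almost intertwines any prescribed finite set of kernels with their
restrictions to the patches. The difficulty is the number of overlaps. It
appears as a constant in the estimates of \cite{Rom}, and in our setting it
grows without control as the error decreases. We therefore use the glued frame
only along a small seam, whose complement splits into finite blocks, and we
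write its coefficients on pairwise disjoint copies of the patches located
inside those blocks. The analysis operator then belongs to the algebra, and the
number of overlaps affects only how small the seam has to be.

Two further ingredients are needed. The first is a continuous choice of the
copies. Amenability yields a fractional choice, which we round by cancelling
short cycles and then averaging orientations of finite forests. Rounding
through forests is classical \cite{LST} and has been used for measurable
matchings \cite{BKS}; the averaging is what makes it continuous. Matching
arguments also appear in \cite{GL} and \cite{GLZZ}, and we claim no priority
for the steps of our proof in the cases treated there. The second ingredient
is a slow rotation that absorbs the seam into the blocks. It descends from the
arguments of Berg \cite{Berg} and Voiculescu \cite{Voi}. The idea of reaching
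two summands by conjugating a positive element is taken from
\cite{BBSTWW,BW}.

Section \ref{sec_prelim} fixes the notation. Section \ref{sec_small} contains
the rounding theorem and the construction of the seam. The surgery is carried
out in Section \ref{sec_zero} for totally disconnected spaces. In Section
\ref{sec_finite} a second surgery joins $d+1$ approximations of that kind and
proves the main result. Section \ref{sec_app} gives the applications.

\section{Preliminaries}
\label{sec_prelim}
\subsection{Nuclear dimension}
We write c.p.c.\ for completely positive and contractive. Such a map has
\emph{order zero} if it preserves orthogonality of positive elements. A
$C^*$-algebra $A$ satisfies $\dimnuc A\leq n$ if, for every finite
$\Ff\subseteq A$ and $\eps>0$, there are finite-dimensional $C^*$-algebras
$F_0,\ldots,F_n$, c.p.c.\ maps $\psi_j:A\to F_j$ and c.p.c.\ order zero maps
$\varphi_j:F_j\to A$ such that
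\[
\Big\lVert a-\sum_{j=0}^n\varphi_j\psi_j(a)\Big\rVert<\eps\qquad(a\in\Ff).
\]
A c.p.c.\ order zero map from a finite-dimensional algebra into a quotient
lifts to a c.p.c.\ order zero map \cite[Proposition 1.2.4]{Win09}.

\subsection{Groupoids and kernels}
Throughout, $G$ is a locally compact, Hausdorff, \'etale groupoid with unit
space $X$. We always assume that $G$ is \emph{principal}: an arrow is
determined by its range $x$ and its source $y$, and we denote it by $(x,y)$.
For $K\subseteq G$ and $U\subseteq X$ we set
\[
K[U]:=\{x : (x,y)\in K\text{ for some }y\in U\},\qquad K[y]:=K[\{y\}].
\]
If $K$ is compact, then $N(K):=\sup_y\#(K\cup K^{-1})[y]$ is finite.

A \emph{twist} is given by a Fell line bundle $\Lb$ over $G$ (see
\cite{Kum,Ren}). Its compactly supported continuous sections form a
$*$-algebra $C_c(G;\Lb)\supseteq C_c(X)$, with operations
\[
(ab)(x,y)=\sum_z a(x,z)b(z,y),\qquad a^*(x,y)=a(y,x)^*.
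\]
For the trivial bundle, the sections are ordinary kernels. Given an orbit $O$,
fix $x_0\in O$ and a unit vector in each fibre $\Lb_{(x,x_0)}$. The regular
representation then lets $a$ act on $\ell^2(O)$ as a matrix with entries of
modulus $\abs{a(x,y)}$, and functions on $X$ act by multiplication. The algebra
\[
A:=C^*_r(G;\Lb)
\]
is the completion with respect to the supremum of these operator norms.
Identities and estimates in $A$ can thus be checked orbit by orbit.

We say that a function $f$ on $X$ is \emph{$(K,\delta)$-slow} if
$\abs{f(x)-f(y)}\leq\delta$ for all $(x,y)\in K$. If $f\in C_0(X)$ is
$(K,\delta)$-slow and $a\in C_c(G;\Lb)$ is supported in the compact set $K$,
Schur's test gives
\begin{equation}
\label{eq_schur}
\norm{[f,a]}\leq N(K)\,\delta\,\norm{a}.
\end{equation}

\subsection{Amenability}
The groupoid $G$ is \emph{amenable} \cite{ADR} if for every compact
$K\subseteq G$ and $\delta>0$ there is a nonnegative $\xi\in C_c(G)$ such that
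$\sum_z\xi(x,z)\leq1$ for all $x$, with equality for $x\in K\cap X$, and
\begin{equation}
\label{eq_reiter}
\sum_z\abs{\xi(x,z)-\xi(y,z)}\leq\delta\qquad((x,y)\in K).
\end{equation}
We call $\xi$ a \emph{$(K,\delta)$-mean}. Its level sets
\[
\Lambda_{z,t}:=\{x : \xi(x,z)>t\}\qquad(z\in X,\ t\geq0)
\]
have at most $N(\supp\xi)$ elements.

\subsection{Local rules}
\label{sec_local}
Suppose now that $X$ is compact and totally disconnected. A \emph{scale} is a
compact open set $K\subseteq G$ with $K=K^{-1}\supseteq X$. Every compact subset
of $G$ lies in a scale. Means for a scale will always be taken locally
constant. This is achieved by uniform approximation within a fixed compact open
set, followed by normalization.

A \emph{translation} is an injective map $s:U\to X$, defined on a clopen set,
whose graph $\{(s(x),x):x\in U\}$ is a compact open subset of $G$. The graph is
compact and totally disconnected, so $\Lb$ has a continuous section of modulus
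one over it. Extending by zero, we get a partial isometry $v\in C_c(G;\Lb)$,
which we call a \emph{lift} of $s$. On each orbit, $v$ maps the basis vector
$\delta_x$ to a unimodular multiple of $\delta_{s(x)}$ if $x\in U$, and to $0$
otherwise.

\begin{lemma}
\label{lem_local}
Let $K\subseteq G$ be compact and open.
\begin{itemize}
\item[(a)] There is a continuous map $c:X\to\{1,\ldots,q\}$, for some $q$, with
$c(x)\neq c(y)$ whenever $(x,y)\in K$ and $x\neq y$. We call it a
\emph{$K$-coloring}.
\item[(b)] Every point has a clopen neighborhood $Y$ with translations
$t_1,\ldots,t_n:Y\to X$ such that $t_1(z),\ldots,t_n(z)$ lists $K[z]$ without
repetition, for all $z\in Y$.
\item[(c)] If $K$ is a scale, every clopen set $Y$ has a clopen subset $P$
such that $Y\subseteq K[P]$ and no two distinct points of $P$ are $K$-related.
\end{itemize}
\end{lemma}
\begin{proof}
Since $G$ is principal, the image of $K\setminus X$ in $X\times X$ is a compact
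set that misses the diagonal. Any fine enough clopen partition of $X$ gives
(a). The source map $K\to X$ is a proper local homeomorphism, hence a finite
covering, and the range map is locally injective. This gives (b). For (c), go
through the colors of a $K$-coloring, and at each step add to $P$ the points of
$Y\setminus K[P]$ having the current color.
\end{proof}

Suppose that finitely many locally constant, compactly supported functions on
$G$ are given as data. The maps $z\mapsto(t_i(z),t_j(z))$ in (b) are
continuous, so after shrinking $Y$ the values of the data on $K[z]\times K[z]$
do not depend on $z\in Y$. Hence a function on $X$, or on a compact open subset
of $G$, is locally constant if its value at $x$, or at $(x,y)$, is computed
from the data on $K[x]\times K[x]$. We then say that it is given by a
\emph{local rule}, and it may be added to the data.

A $K^2$-coloring, for a scale $K$, is injective on each $K[x]$ and so orders
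it. Whenever a choice has to be made within such a set, we take the
lexicographically first option. With this convention, each construction in
Section \ref{sec_small} is a finite succession of local rules, and produces
clopen sets and locally constant functions.

\section{Small sets}
\label{sec_small}
In this section we assume the following.
\begin{itemize}
\item $X$ is compact and totally disconnected.
\item $G$ is amenable.
\end{itemize}
Let $U,Y\subseteq X$ be clopen. We say that $U$ is \emph{$\eps$-small in $Y$}
if there is a nonnegative, locally constant $p\in C_c(G)$ such that
\begin{equation}
\label{eq_small}
\sum_y p(x,y)\geq1_U(x),\qquad\sum_x p(x,y)\leq\eps\,1_Y(y).
\end{equation}
We call $p$ a \emph{transport}. Smallness passes to clopen subsets of $U$, and
under finite unions the constants $\eps$ add up.

\subsection{Rounding a transport}
We first show that a small set has many disjoint copies.
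\begin{theorem}
\label{th_round}
Let $U$ be $\frac1{n+2}$-small in $Y$, with transport $p$. Then there are
translations $s_1,\ldots,s_n:U\to Y$ with pairwise disjoint images, such that
$p(x,s_j(x))>0$ for all $x\in U$ and all $j$.
\end{theorem}
\begin{rem}
This is a form of dynamical comparison. For actions of amenable groups,
comparison is due to Glasner and Liu \cite{GL}.
\end{rem}
\begin{proof}
Consider the bipartite graph whose vertex set is the disjoint union of a copy
of $U$ and a copy of $Y$, and in which $x\in U$ and $y\in Y$ are joined by an
edge of weight $(n+2)p(x,y)$ when this number is positive. The weights add up
to at least $n+2$ at each vertex of $U$, and to at most $1$ at each vertex of
$Y$. Let $K\supseteq\supp p$ be a scale, let $\xi$ be a $(K,1/4)$-mean and put
$\ell:=2N(\supp\xi)$.

We begin by removing all cycles of length at most $\ell$. Fix a
$K^{2\ell}$-coloring. Label each such cycle by the sequence of colors and sides
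of its vertices, read from the vertex and in the direction that make the
sequence lexicographically least. There are finitely many labels. If two cycles
share a vertex, the coloring is injective on the set of all points underlying
them. Hence distinct cycles with the same label are disjoint.

Treat the labels one at a time. In each cycle with the current label whose
edges are all still present, let $\mu$ be the least weight of an odd-numbered
edge. Subtract $\mu$ from the odd-numbered edges, add $\mu$ to the even-numbered
ones, and delete the edges of weight zero. This is a local rule. It destroys
the cycle, creates no edge, and preserves the sum of the weights at every
vertex. The final graph has no cycle of length at most $\ell$. All its weights
are at most $1$, so each vertex of $U$ has at least $n+2$ neighbors.

For $z\in X$ and $t\geq0$, at most $\ell$ vertices lie over $\Lambda_{z,t}$, so
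they span a forest. Orient each tree of this forest towards its first vertex.
Then every vertex has at most one outgoing edge. For adjacent vertices $v,v'$
set
\[
\omega(v,v'):=\sum_z\big\lvert\{t\geq0 : v\to v'\text{ in the forest over }
\Lambda_{z,t}\}\big\rvert,
\]
where $\abs{\cdot}$ is Lebesgue measure. This function is given by a local
rule. Identifying vertices with their underlying points in the arguments of
$\xi$, we have
\begin{align}
\label{eq_out}
\sum_{v'}\omega(v,v')&\leq\sum_z\xi(v,z)=1,\\
\label{eq_both}
\omega(v,v')+\omega(v',v)&=\sum_z\min\{\xi(v,z),\xi(v',z)\}\geq\frac78.
\end{align}
Assign a vertex $y\in Y$ to its neighbor $x\in U$ if $\omega(y,x)>1/2$. By
\eqref{eq_out}, each $y$ is assigned to at most one $x$. If a neighbor $y$ of
$x$ is not assigned to $x$, then $\omega(x,y)\geq3/8$ by \eqref{eq_both}. By
\eqref{eq_out}, this happens for at most two neighbors of $x$. Thus at least
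$n$ points are assigned to $x$, and we let $s_j(x)$ be the $j$-th of them.
\end{proof}

The copies can also be kept away from each other. We obtain this by repeated
halving, as in the degree splitting arguments of distributed computing
\cite{GS}.
\begin{lemma}
\label{lem_sep}
For every scale $H$ and $m\geq1$ there is $n$ with the following property. If
$s'_1,\ldots,s'_n:Z\to X$ are translations with disjoint images, then there are
translations $s_1,\ldots,s_m:Z\to X$ such that
$s_j(z)\in\{s'_1(z),\ldots,s'_n(z)\}$ and
\[
(s_i(z),s_j(z'))\notin H\qquad\text{whenever }(i,z)\neq(j,z').
\]
\end{lemma}
\begin{proof}
Call the points $s'_j(z)$ the candidates of $z$. Fix an $H^2$-coloring and two
distinct colors. The $H$-related pairs of points having these two colors are
pairwise disjoint. Let $r(y)$ be the first member of the pair containing $y$,
and let $r(y):=y$ if there is no such pair.

Suppose that each $z\in Z$ has $2k+4$ candidates, and that no point is a
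candidate twice. Then
\[
p(z,y'):=\frac{\#\{\text{candidates $y$ of $z$ with }r(y)=y'\}}{2k+4}
\]
is a transport showing that $Z$ is $\frac1{k+2}$-small in $X$. Theorem
\ref{th_round} gives each $z$ exactly $k$ points $y'$ with $p(z,y')>0$, none of
them used twice. For each of these, retain one candidate $y$ of $z$ with
$r(y)=y'$. Now each $z$ has $k$ candidates, and no pair has both of its members
retained.

Repeat this for every pair of colors. It suffices to take for $n$ the number
obtained from $m$ by applying $k\mapsto2k+4$ once for each pair.
\end{proof}

\subsection{Constructing the seam}
Let $K$ be a scale. The \emph{$K$-components} of a set $T\subseteq X$ are the
connected components of the graph on $T$ that joins $K$-related points. We say
that $T$ is \emph{$K$-finite} if it is clopen and its $K$-components have
uniformly bounded cardinality. We look for $K$-finite sets with small
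complement. The first step is a greedy selection in the manner of Ornstein and
Weiss \cite{OW}.

\begin{lemma}
\label{lem_one}
For every clopen set $Y$, scale $K$ and $\eps>0$, there is a $K$-finite set
$T\subseteq Y$ such that $Y\setminus T$ is $2\eps$-small in $Y$.
\end{lemma}
\begin{proof}
Let $\xi$ be a $(K,\eps^2/N(K))$-mean supported in a scale $E$. Put
\[
L_{z,t}:=\Lambda_{z,t}\cap Y,\qquad
\partial_{z,t}:=(K[L_{z,t}]\cap Y)\setminus L_{z,t}.
\]
Both sets lie in $KE[z]$. Fix an $EK^2E$-coloring, so that the sets $KE[z]$
are disjoint for distinct $z$ of the same color.

Start with $W:=Y$ and $T:=\emptyset$. Go through all pairs consisting of a
color and a number $t\in\{0\}\cup\xi(G)$; there are finitely many, and they
account for all the sets $L_{z,t}$. For each $z$ of the current color, consider
$P:=L_{z,t}\cap W$. If
\[
P\neq\emptyset\quad\text{and}\quad\#\partial_{z,t}\leq\eps\,\#P,
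\]
then accept $P$: add it to $T$ and delete $L_{z,t}\cup\partial_{z,t}$ from $W$.
The accepted sets are disjoint, have at most $N(E)$ elements, and no two of them
contain $K$-related points. Hence $T$ is $K$-finite.

Every deleted point outside $T$ belongs to the set $\partial_{z,t}$ of some
accepted $P$. For each accepted $P$, spread a unit mass from each point of
$\partial_{z,t}$ uniformly over $P$. This shows that the set of those points is
$\eps$-small in $Y$.

It remains to treat the final set $W$. Since $W$ only decreases during the
process, it satisfies $\eps\,\#(L_{z,t}\cap W)\leq\#\partial_{z,t}$ for all $z$
and $t$. Define
\[
p(x,y):=\sum_z\int_0^1
\frac{1_{L_{z,t}\cap W}(x)\,1_{\partial_{z,t}}(y)}{\#\partial_{z,t}}\,dt,
\]
with $0/0:=0$. For $x\in W$ we get $\sum_yp(x,y)=\sum_z\xi(x,z)=1$. If
$y\in\partial_{z,t}$, then $y\in Y$ and $\xi(y,z)\leq t<\xi(x,z)$ for some
$x\in K[y]$. Therefore $p(\cdot,y)=0$ for $y\notin Y$, and
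\[
\sum_xp(x,y)\leq\frac1\eps\sum_{x\in K[y]}\sum_z\abs{\xi(x,z)-\xi(y,z)}\leq\eps.
\]
So $W$ is $\eps$-small in $Y$ as well.
\end{proof}

We need one seam that is small in several sets at once, although these sets
may have very different sizes. We obtain it by joining the solutions for the
individual sets along wide overlaps.
\begin{prop}
\label{prop_seam}
Let $Y_1,\ldots,Y_q$ be clopen sets, $K$ a scale and $0<\eps\leq1/2$. There is
a $K$-finite set $T$ such that $Y_k\setminus T$ is $3\eps$-small in
$Y_k\cap T$, for every $k$.
\end{prop}
\begin{proof}
Fix an integer $M\geq2q^2/\eps$. By Lemma \ref{lem_one} there are
$K^{2M}$-finite sets $T_i\subseteq Y_i$ such that $Y_i\setminus T_i$ is
$\eps/2$-small in $Y_i$. For fixed $i$, the sets $K^M[C]$ are pairwise disjoint
as $C$ runs over the $K^{2M}$-components of $T_i$. The shells
\[
S_j(C):=K^j[C]\setminus K^{j-1}[C]\qquad(1\leq j\leq M)
\]
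are disjoint subsets of $K^M[C]$. Averaging over $j$, we find $j=j(C)$ such
that
\[
\sum_{k=1}^q\frac{\#(S_j(C)\cap Y_k)}{\#(K^M[C]\cap Y_k)}\leq\frac qM,
\]
again with $0/0:=0$. Let
\[
R_i:=\bigcup_CS_{j(C)}(C),\qquad Q_i:=\bigcup_CK^{j(C)-1}[C],\qquad
T:=\bigcup_iQ_i\setminus\bigcup_iR_i.
\]
A $K$-path that starts in $K^{j(C)-1}[C]$ cannot leave this set without
entering $S_{j(C)}(C)$. Hence $T$ is $K$-finite. Spreading each point of
$S_{j(C)}(C)\cap Y_k$ uniformly over $K^M[C]\cap Y_k$ shows that $R_i\cap Y_k$
is $q/M$-small in $Y_k$. Since
\[
Y_k\setminus T\subseteq(Y_k\setminus T_k)\cup\bigcup_i(R_i\cap Y_k),
\]
the set $Y_k\setminus T$ is $\eps$-small in $Y_k$.

Next we enlarge $T$, which preserves this smallness. Suppose that the
$K$-components of $T$ have at most $n$ points. Apply Lemma \ref{lem_local} (c)
to $Y_1$ and $K^{n+1}$, obtaining a set $P$. A shortest $K$-path in $T\cup P$
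between distinct points of $P$ would have its interior in one component of $T$,
and so would have length at most $n+1$. This is impossible. Hence every
component of $T\cup P$ contains at most one point of $P$, and has at most
$1+nN(K)$ elements. We replace $T$ by $T\cup P$, and repeat the operation with
$Y_2,\ldots,Y_q$. Afterwards $T$ is still $K$-finite, and there is a scale $H$
with $Y_k\subseteq H[Y_k\cap T]$ for all $k$.

Finally, fix $k$ and put $U:=Y_k\setminus T$. Take a transport $p$ for the
$\eps$-smallness of $U$ in $Y_k$, normalized so that $\sum_yp(x,y)=1_U(x)$. Let
$r(x,y):=1$ if $x\in U$ and $y$ is the first point of $H[x]\cap Y_k\cap T$, and
$r(x,y):=0$ otherwise. Using products of kernels, set
\[
p':=\sum_{j=1}^\nu p^j\,1_T+p^\nu r.
\]
This transport moves mass according to $p$ until it reaches $T$, for at most
$\nu$ steps, and then moves the remainder by $r$. Thus $\sum_yp'(x,y)=1_U(x)$,
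and $p'(\cdot,y)=0$ unless $y\in Y_k\cap T$. Moreover,
\[
\sum_xp'(x,y)\leq\sum_{j=1}^\nu\eps^j+N(H)\eps^\nu\leq3\eps
\]
when $\nu$ is large.
\end{proof}

\section{Surgery in dimension zero}
\label{sec_zero}
\subsection{The glued analysis operators}
\label{sec_glued}
We fix the following ingredients.
\begin{itemize}
\item An amenable groupoid $G$ with compact, totally disconnected unit space,
and a twist $\Lb$.
\item A finite set of contractions $\Ff=\Ff^*\subseteq C_c(G;\Lb)$, all
supported in a scale $K$. We write $N:=N(K)$.
\item An integer $m\geq1$ and a number $0<\delta<1$.
\end{itemize}

\begin{prop}
\label{prop_glue}
There are a $K$-finite set $T'$, locally constant functions $g,h:X\to[0,1]$
and contractions $V_1,\ldots,V_m\in A$ with the following properties, where
$\Omega:=\{g>0\}$.
\begin{itemize}
\item[(a)] $g$ and $h$ are $(K,\delta)$-slow, $gh=0$, and $g=1$ outside $T'$.
\item[(b)] $V_j^*V_j1_\Omega=1_\Omega$, and $V_i^*V_j=0$ for $i\neq j$.
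\item[(c)] $1_\Omega V_j=0$ and $hV_j=\frac jmV_j$.
\item[(d)] $\norm{[V_j,a]}\leq2N\delta$ for all $a\in\Ff$.
\end{itemize}
\end{prop}
\begin{rem}
In the notation of the proof, the vectors $\eta_zJ_ze_i$ form a tight frame for
$\ell^2(O)$, obtained from local bases and a partition of unity; compare
\cite[Section 4]{Rom}. The operator $V_j$ computes the coefficients belonging
to the patches centered on the seam, and writes them on the $j$-th copies of
those patches.
\end{rem}
\begin{proof}
Let $\xi$ be a $(K,\delta^2)$-mean supported in a scale $E$, and put
$\eta_z(x):=\xi(x,z)^{1/2}$. Then $\eta_z$ is supported in $E[z]$, and
\begin{equation}
\label{eq_eta}
\sum_z\eta_z(x)^2=1,\qquad
\sum_z\abs{\eta_z(x)-\eta_z(y)}^2\leq\delta^2\quad((x,y)\in K).
\end{equation}
The \emph{patch} centered at $z$ is $B_z:=KE[z]$.

We first sort the patches into finitely many types. Lemma \ref{lem_local} (b)
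gives a clopen partition $Y_1,\ldots,Y_q$ of $X$ and translations
$t_{k,1},\ldots,t_{k,n_k}$ on $Y_k$ that list $B_z$ for $z\in Y_k$. Choose
lifts $v_{k,i}$. For $z\in Y_k$ in an orbit $O$, let
\[
J_z:\bC^{n_k}\to\ell^2(O),\qquad J_ze_i:=v_{k,i}\delta_z.
\]
This is an isometry onto $\ell^2(B_z)$. The matrix $M_a(z):=J_z^*aJ_z$ has
entries $(v_{k,i}^*av_{k,i'})(z,z)$, which are continuous in $z$. After
refining the partition, we may assume that the set
$\{i : t_{k,i}(z)\in E[z]\}$ is constant on each $Y_k$, and that
\begin{equation}
\label{eq_type}
\norm{M_a(z)-M_a(z')}\leq\delta\qquad(z,z'\in Y_k,\ a\in\Ff).
\end{equation}

Now we choose the seam and the copies. Fix an integer $\ell\geq1/\delta$, and
let $n$ be given by Lemma \ref{lem_sep} for $H:=EK^{2\ell}E$ and $m$. By
Proposition \ref{prop_seam} there is an $EK^{4\ell+1}E$-finite set $T$ such that
each $Y_k\setminus T$ is $\frac1{n+2}$-small in $Y_k\cap T$. Put
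$Z:=X\setminus T$. Applying Theorem \ref{th_round} for each $k$, and then Lemma
\ref{lem_sep}, we obtain translations $s_1,\ldots,s_m:Z\to T$ such that
$s_j(Z\cap Y_k)\subseteq Y_k$ and the sets
\begin{equation}
\label{eq_disjoint}
K^\ell E[s_j(z)]\qquad(z\in Z,\ 1\leq j\leq m)
\end{equation}
are pairwise disjoint.

Write $\dist(x,U):=\inf\{i\geq0 : x\in K^i[U]\}$, and define
\begin{align*}
T'&:=K^{2\ell}E[T],\\
g(x)&:=\min\big\{1,\ \ell^{-1}\dist(x,K^\ell E[T])\big\},\\
h(x)&:=\max_{1\leq j\leq m}\ \frac jm\,
\max\big\{0,\ 1-\ell^{-1}\dist(x,E[s_j(Z)])\big\}.
\end{align*}
If two $K$-related points lie in $K^{2\ell}E[y]$ and $K^{2\ell}E[y']$, then
$(y,y')\in EK^{4\ell+1}E$. Hence each $K$-component of $T'$ lies in
$K^{2\ell}E[C]$ for a single $EK^{4\ell+1}E$-component $C$ of $T$, and $T'$ is
$K$-finite. We have $\Omega=X\setminus K^\ell E[T]$, and $h$ vanishes on this
set because $s_j(Z)\subseteq T$. The rest of (a) is clear from the definitions.
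Since the sets \eqref{eq_disjoint} are disjoint, $h=j/m$ on $E[s_j(Z)]$.

Let $\sigma_j$ be a lift of $s_j$. Put $\eta_{k,i}(z):=\eta_z(t_{k,i}(z))$ for
$z\in Y_k$, and $0$ elsewhere. We define
\[
V_j:=\sum_{k,i}v_{k,i}\,\sigma_j\,\eta_{k,i}\,v_{k,i}^*\in C_c(G;\Lb).
\]
On an orbit $O$ this operator is
\begin{equation}
\label{eq_V}
V_jf=\sum_{z\in Z\cap O}\tau_{j,z}(\eta_zf),\qquad
\tau_{j,z}:=\lambda_{j,z}J_{s_j(z)}J_z^*,
\end{equation}
where $\sigma_j\delta_z=\lambda_{j,z}\delta_{s_j(z)}$. The map $\tau_{j,z}$
takes $\ell^2(B_z)$ unitarily onto $\ell^2(B_{s_j(z)})$, and takes
$\ell^2(E[z])$ onto $\ell^2(E[s_j(z)])$. The spaces $\ell^2(B_{s_j(z)})$ are
mutually orthogonal, by \eqref{eq_disjoint}. Hence $V_i^*V_j=0$ for $i\neq j$,
and $V_j^*V_j$ is multiplication by $\sum_{z\in Z}\eta_z^2\leq1$. For $z\in T$
the function $\eta_z$ vanishes on $\Omega$, so this sum equals $1$ there. This
proves (b). The range of $V_j$ consists of functions supported in $E[s_j(Z)]$,
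which proves (c).

For (d), let $a\in\Ff$ and $f\in\ell^2(O)$. By \eqref{eq_V},
\[
aV_jf-V_jaf=\sum_z(a\tau_{j,z}-\tau_{j,z}a)(\eta_zf)
+\sum_z\tau_{j,z}[a,\eta_z]f.
\]
Since $a$ maps $\ell^2(E[y])$ into $\ell^2(B_y)$ for every $y$, the terms of the
first sum are
\[
\lambda_{j,z}J_{s_j(z)}\big(M_a(s_j(z))-M_a(z)\big)J_z^*(\eta_zf).
\]
They are orthogonal, so by \eqref{eq_eta} and \eqref{eq_type} the first sum has
norm at most $\delta\norm f$. The terms of the second sum are orthogonal too.
For each $x\in O$, Minkowski's inequality and \eqref{eq_eta} give
\[
\Big(\sum_z\big\lvert([a,\eta_z]f)(x)\big\rvert^2\Big)^{1/2}
\leq\delta\sum_{y\in K[x]}\abs{f(y)}.
\]
By Schur's test, the second sum has norm at most $N\delta\norm f$.
\end{proof}

\subsection{Absorbing the seam}
On the $m$ copies of the seam, $h$ takes the values $1/m,2/m,\ldots,1$. Shifting
these values by one place frees any one of them, at a cost of order $1/m$. The
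next lemma does this continuously.
\begin{lemma}
\label{lem_rot}
Let $D:=\operatorname{diag}(0,\frac1m,\ldots,1)\in M_{m+1}(\bC)$, and let
$e_{00}$ be the projection onto the first coordinate. There is a path of
unitaries $w:[0,1]\to M_{m+1}(\bC)$, with $w(0)=I$ and Lipschitz constant at
most $\pi m$, such that
\[
\norm{w(s)Dw(s)^*-D-se_{00}}\leq2/m\qquad(0\leq s\leq1).
\]
\end{lemma}
\begin{proof}
Denote the standard basis by $e_0,\ldots,e_m$. Let $R_j$ be the permutation
matrix that exchanges $e_j$ and $e_{j+1}$, and put $\Pi_0:=I$ and
$\Pi_j:=R_0\cdots R_{j-1}$. The path
\[
r_j(t):=\tfrac12(I+R_j)+\tfrac12e^{\pi\mathrm{i}t}(I-R_j)\qquad(0\leq t\leq1)
\]
consists of unitaries and joins $I$ to $R_j$. Set $w(s):=\Pi_jr_j(ms-j)$ for
$j/m\leq s\leq(j+1)/m$.

The matrix $r_j(t)$ acts nontrivially only on the span of $e_j$ and $e_{j+1}$,
where $D$ is within $1/(2m)$ of a scalar. Hence
$\norm{r_j(t)Dr_j(t)^*-D}\leq1/m$. The matrix $\Pi_j$ sends $e_j$ to $e_0$,
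sends $e_i$ to $e_{i+1}$ for $i<j$, and fixes the other basis vectors. So
$\Pi_jD\Pi_j^*-D-se_{00}$ is diagonal, with entries of modulus at most $1/m$.
\end{proof}

\begin{theorem}
\label{th_zero}
Let $G$ be amenable, with $X$ compact and totally disconnected. For every
finite $\Ff\subseteq A$ and $\eps>0$ there are a finite-dimensional
$C^*$-subalgebra $F\subseteq A$, a unitary $u\in A$ and c.p.c.\ maps
$\psi_0,\psi_1:A\to F$ such that
\[
\norm{a-\psi_0(a)-u\psi_1(a)u^*}<\eps\qquad(a\in\Ff).
\]
In particular, $\dimnuc A\leq1$.
\end{theorem}
\begin{rem}
The unitary $u$ does not normalize $C(X)$ in general. For approximations that
respect the diagonal and its normalizers, the number of summands exceeds the
dynamic asymptotic dimension \cite{LLW}.
\end{rem}
\begin{proof}
By density and scaling, we may assume that $\Ff$ is as in Section
\ref{sec_glued}. Apply Proposition \ref{prop_glue}, with $m$ and $\delta$ to be
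chosen later. Put $V_0:=1$ and $W_j:=V_j1_\Omega$ for $0\leq j\leq m$. By (b)
and (c), $W_j^*W_j=1_\Omega$ and $W_i^*W_j=0$ for $i\neq j$. Hence
\[
\Phi:M_{m+1}(C(\Omega))\to A,\qquad
\Phi\big((f_{ij})\big):=\sum_{i,j}W_if_{ij}W_j^*,
\]
is a $*$-homomorphism. Let $P:=\Phi(I)$. By (a) and (c) we have $hP=\Phi(D)$,
and in particular $h$ commutes with $P$. Also $g=\Phi(ge_{00})$. The element
\[
u:=\Phi(w\circ g)+1-P
\]
is unitary, and Lemma \ref{lem_rot} gives
\begin{equation}
\label{eq_absorb}
\norm{uhu^*-(g+h)}=\big\lVert\Phi\big((w\circ g)D(w\circ g)^*-D-ge_{00}\big)
\big\rVert\leq2/m.
\end{equation}

Let $c_{ij}(x)$ be the entries of $w(g(x))-I$. These functions are bounded by
$2$, are $(K,\pi m\delta)$-slow, and vanish outside $\Omega$ because $w(0)=I$.
Therefore $u-1=\sum_{i,j}V_ic_{ij}V_j^*$. Using (d), $\Ff=\Ff^*$ and
\eqref{eq_schur}, we obtain
\begin{equation}
\label{eq_central}
\norm{[u,a]}\leq(m+1)^2(8+\pi m)N\delta\qquad(a\in\Ff).
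\end{equation}

The functions $f_0:=1-g-h$ and $f_1:=h$ take values in $[0,1]$ and vanish
outside $T'$. Their square roots are $(K,\sqrt{2\delta})$-slow. By
\eqref{eq_schur}, the c.p.c.\ maps $\theta_j(a):=f_j^{1/2}af_j^{1/2}$ satisfy
$\norm{\theta_j(a)-f_ja}\leq N\sqrt{2\delta}$ for $a\in\Ff$. Since
$a=f_0a+(g+h)a$, it follows from \eqref{eq_absorb} and \eqref{eq_central} that
\[
\norm{a-\theta_0(a)-u\theta_1(a)u^*}
\leq\frac2m+2N\sqrt{2\delta}+(m+1)^2(8+\pi m)N\delta.
\]
We choose first $m$ and then $\delta$ so that this is less than $\eps/2$.

For $a\in\Ff$, the sections $\theta_j(a)$ are supported in the subgroupoid $R$
generated by $X$ and the arrows of $K$ with both ends in $T'$. Since $T'$ is
$K$-finite, $R$ is compact and open. Order its classes by an $R$-coloring, and
let $U_n$ be the clopen set of first points of the classes with $n$ elements.
Let $v_i$ be a lift of the translation that sends $z\in U_n$ to the $i$-th point
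of its class. The maps $(f_{ij})\mapsto\sum_{i,j}v_if_{ij}v_j^*$ identify the
finite direct sum $\bigoplus_nM_n(C(U_n))$ with the algebra of sections
supported in $R$.

Locally constant functions are dense in $C(U_n)$. So there is a unital
finite-dimensional subalgebra $F\subseteq A$ whose distance to each
$\theta_j(a)$, $a\in\Ff$, is less than $\eps/8$. Arveson's extension theorem
gives a c.p.c.\ map $\Psi:A\to F$ that is the identity on $F$. The maps
$\psi_j:=\Psi\circ\theta_j$ have the required property.
\end{proof}

\begin{corollary}
\label{cor_zero}
If $G$ is amenable and $X$ is locally compact and totally disconnected, then
$\dimnuc A\leq1$.
\end{corollary}
\begin{proof}
A finite subset of $C_c(G;\Lb)$ lies in the corner
$1_UA1_U=C^*_r(G|_U;\Lb)$ for some compact open $U\subseteq X$. The groupoid
$G|_U$ is amenable. Indeed, let $\xi$ be a mean for $G$ supported in a compact
open set $E$. Choose a continuous section $z\mapsto(r(z),z)\in E$, with
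$r(z)\in U$, over the compact open set $E^{-1}[U]$. The push-forwards of the
measures $\xi(x,\cdot)$, $x\in U$, under $r$ define a mean for $G|_U$ with the
same $\delta$. Now apply Theorem \ref{th_zero} to $G|_U$, and compose the maps
$\psi_j$ with the compression by $1_U$.
\end{proof}

\section{Surgery in finite dimension}
\label{sec_finite}
In this section we assume the following.
\begin{itemize}
\item $G$ is second countable and amenable.
\item $X$ has covering dimension $d<\infty$.
\end{itemize}
We cut $X$ in $d+1$ different ways, each of which makes it totally
disconnected. Each cut gives an approximation with two summands, but with
discontinuous coefficients. We then join the approximations, using each one
only away from its discontinuities. Passing to zero-dimensional extensions is a
familiar device in this subject; see \cite{KS}.

\subsection{Cutting the space}
\begin{lemma}
\label{lem_decomp}
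There are $G$-invariant subsets $X_0,\ldots,X_d$, of dimension at most zero,
that cover $X$.
\end{lemma}
\begin{proof}
Covering dimension and inductive dimension agree on separable metrizable spaces
\cite[Theorem 1.7.7]{Eng}. Let $Y\subseteq X$ be invariant, with
$\dim Y\leq n$. Choose a countable base of $Y$ whose members have relative
boundaries of dimension at most $n-1$. Let $Y'$ be the union of the orbits that
meet one of these boundaries.

The groupoid $G$ is covered by countably many compact bisections. Hence $Y'$ is
a countable union of closed subsets of $Y$, each homeomorphic to a subset of
one of the boundaries. By the sum theorem \cite[Theorem 1.5.3]{Eng},
$\dim Y'\leq n-1$. The invariant set $Y\setminus Y'$ has a base of relatively
clopen sets. The lemma follows by induction, starting from $Y=X$.
\end{proof}

Let $\mathcal B_i$ be the family of relatively compact sets $U\subseteq X$ with
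$\partial U\cap X_i=\emptyset$. It is closed under finite unions and
differences. By the separation theorem for zero-dimensional subspaces
\cite[Theorem 1.2.11]{Eng}, it contains a base of $X$. Consequently the algebra
\[
D_i:=\overline{\operatorname{span}}\,\{1_U:U\in\mathcal B_i\}
\subseteq\ell^\infty(X)
\]
contains $C_0(X)$.

\begin{lemma}
\label{lem_ext}
There is a $C^*$-algebra $A_i$ with $\dimnuc A_i\leq1$ that contains $A$ and
$D_i$, with their copies of $C_0(X)$ identified, and that is the closed span of
the products $1_Ub$ with $U\in\mathcal B_i$ and $b\in C_c(G;\Lb)$.
\end{lemma}
\begin{proof}
The algebra $D_i$ is generated by projections, so its spectrum $\widetilde X$
is totally disconnected. The inclusion $C_0(X)\subseteq D_i$ is nondegenerate,
and so it induces a proper surjection $\pi:\widetilde X\to X$.

Let $t:Y\to Y'$ be the homeomorphism given by an open bisection of $G$. The
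ideal of $D_i$ generated by $C_0(Y)$ is the closed span of the functions $1_U$
with $U\in\mathcal B_i$ and $\overline U\subseteq Y$. For these sets we have
$t(U)\in\mathcal B_i$, because $X_i$ is invariant. Hence $t$ induces a
homeomorphism $\pi^{-1}(Y)\to\pi^{-1}(Y')$ that covers it. These homeomorphisms
are compatible with restriction and composition, so they define an action of
$G$ on $\widetilde X$.

The groupoid $\widetilde G:=G\ltimes\widetilde X$ is locally compact,
Hausdorff, \'etale and principal. The projection $\widetilde G\to G$ is proper,
and $\pi$ maps each orbit bijectively onto an orbit. Therefore means pull back
to means, and $\widetilde G$ is amenable. Let $\widetilde\Lb$ be the pull-back
of $\Lb$, and put $A_i:=C^*_r(\widetilde G;\widetilde\Lb)$. By Corollary
\ref{cor_zero}, $\dimnuc A_i\leq1$. Pulling back sections embeds $A$
isometrically in $A_i$, since the orbit representations correspond.

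Finally, a compactly supported section of $\widetilde\Lb$ is a finite sum of
sections lying over bisections of $G$ on which $\Lb$ is trivial. Each of these
has the form $fb$, with $f\in D_i$ and $b\in C_c(G;\Lb)$.
\end{proof}

\subsection{Joining the approximations}
Since the sets $X_i$ are invariant, the regions where the different
approximations are continuous overlap as widely as we wish along the orbits.
\begin{lemma}
\label{lem_pou}
Let $\Delta_i\subseteq X\setminus X_i$ $(0\leq i\leq d)$ and $K\subseteq G$ be
compact, and let $\delta>0$. There are $(K,\delta)$-slow functions
$\rho_i\in C_c(X)$, with values in $[0,1]$, such that $\rho_i=0$ on $\Delta_i$
and $\sum_i\rho_i^2=1$ on $K\cap X$.
\end{lemma}
\begin{proof}
Let $\xi$ be a $(K,\delta^2)$-mean. The compact set
$\Delta_i':=(\supp\xi)^{-1}[\Delta_i]$ misses $X_i$, by invariance. Hence the
open sets $X\setminus\Delta_i'$ cover $X$. Take a continuous partition of unity
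$\chi_0,\ldots,\chi_d$ with $\chi_i=0$ on $\Delta_i'$, and set
\[
\rho_i(x):=\Big(\sum_z\xi(x,z)\chi_i(z)\Big)^{1/2}.
\]
By \eqref{eq_reiter}, $\rho_i^2$ is $(K,\delta^2)$-slow, so $\rho_i$ is
$(K,\delta)$-slow. The other properties are immediate.
\end{proof}

\begin{theorem}
\label{th_main}
Let $G$ be a second countable, locally compact, Hausdorff, \'etale groupoid
with unit space $X$. If $G$ is principal and amenable, then for every twist
$\Lb$,
\[
\dimnuc C^*_r(G;\Lb)\leq2\dim X+1.
\]
\end{theorem}
\begin{rem}
For $d=\dim X=0$ the bound is attained by every such algebra that is not AF,
for example by the crossed product of a minimal homeomorphism of the Cantor
set. For $d\geq1$, the example $G=X$ shows that no bound below $d$ is possible.
We do not determine the best constant between $d$ and $2d+1$.
\end{rem}
\begin{proof}
We may assume that $d=\dim X$ is finite. Let $\Ff\subseteq C_c(G;\Lb)$ be finite
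and let $\eps>0$. By Lemma \ref{lem_ext}, for $0\leq i\leq d$ and $j=0,1$ there
are finite-dimensional algebras $F_{ij}$, c.p.c.\ maps $\psi_{ij}:A\to F_{ij}$
and c.p.c.\ order zero maps $\varphi_{ij}:F_{ij}\to A_i$ such that
\begin{equation}
\label{eq_local}
\norm{a-\varphi_{i0}\psi_{i0}(a)-\varphi_{i1}\psi_{i1}(a)}<\eps
\qquad(a\in\Ff).
\end{equation}
Let $\mathcal S_i\subseteq A_i$ be a finite set that contains $\Ff$ and whose
span contains the ranges of $\varphi_{i0}$ and $\varphi_{i1}$.

Given $n\geq1$, approximate each element of $\mathcal S_i$ within $1/n$ by a
finite sum of products $1_Ub$ as in Lemma \ref{lem_ext}. Let $\Delta_i$ be the
union of the boundaries of the sets $U$ that occur. It is a compact subset of
$X\setminus X_i$. If $\rho\in C_c(X)$ vanishes on $\Delta_i$, then $\rho1_U$ is
continuous, and so $\rho1_Ub\rho\in A$. Moreover, $[\rho,1_Ub]=1_U[\rho,b]$.

Apply Lemma \ref{lem_pou} with a compact set $K$ that contains the supports of
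all the sections $b$ and the ranges of the supports of the elements of $\Ff$.
Take $\delta$ so small that, by \eqref{eq_schur}, the commutators with the
approximating sums have norm at most $1/n$. We obtain functions $\rho_{i,n}$
such that $\sum_i\rho_{i,n}^2a=a$ for $a\in\Ff$ and, as $n\to\infty$,
\begin{equation}
\label{eq_limits}
\norm{[\rho_{i,n},y]}\to0,\qquad\dist(\rho_{i,n}y\rho_{i,n},A)\to0
\qquad(y\in\operatorname{span}\mathcal S_i).
\end{equation}

By the first limit, $x\mapsto(\rho_{i,n}\varphi_{ij}(x)\rho_{i,n})_n$ defines a
c.p.c.\ order zero map from $F_{ij}$ to $\ell^\infty(A_i)/c_0(A_i)$. By the
second, its range lies in the subalgebra $\ell^\infty(A)/c_0(A)$. Lifting it,
we get c.p.c.\ order zero maps $\varphi_{ij,n}:F_{ij}\to A$ with
\[
\norm{\varphi_{ij,n}(x)-\rho_{i,n}\varphi_{ij}(x)\rho_{i,n}}\to0
\qquad(x\in F_{ij}).
\]
For $a\in\Ff$ we have $\sum_i\rho_{i,n}a\rho_{i,n}\to a$, by
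\eqref{eq_limits}. Together with \eqref{eq_local}, this gives
\[
\limsup_{n\to\infty}\Big\lVert a-\sum_{i=0}^d\sum_{j=0}^1
\varphi_{ij,n}\psi_{ij}(a)\Big\rVert\leq(d+1)\eps.
\]
There are $2d+2$ summands and $\eps$ is arbitrary, so the theorem follows.
\end{proof}

\section{Applications}
\label{sec_app}
\subsection{Algebras with a diagonal}
A \emph{diagonal} in a $C^*$-algebra is a Cartan subalgebra whose pure states
have unique extensions. A separable algebra with a diagonal $C_0(X)$ has the
form $C^*_r(G;\Lb)$, with $G$ a second countable principal \'etale groupoid over
$X$ \cite{Kum,Ren}. This algebra is nuclear if and only if $G$ is amenable
\cite{Tak}. Hence Theorem \ref{th_main} can be stated without groupoids.
\begin{theorem}
\label{th_diag}
If a separable nuclear $C^*$-algebra $A$ has a diagonal $C_0(X)$, then
$\dimnuc A\leq2\dim X+1$.
\end{theorem}
\begin{rem}
Suppose that $\dim X<\infty$. If $A$ is simple and non-elementary, it follows
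that $A$ is $\Zs$-stable \cite{Win12,Tik}. The preprint \cite{OAI} gives
$\Zs$-stability, and the bound $\dimnuc A\leq1$, under the weaker assumption
that $A$ has no nonzero elementary ideal subquotient.
\end{rem}

\subsection{Crossed products}
\begin{theorem}
Let a countable group $\Gamma$ act freely and amenably on a second countable,
locally compact Hausdorff space $X$ of finite dimension $d$.
\begin{itemize}
\item[(a)] $\dimnuc(C_0(X)\rtimes_r\Gamma)\leq2d+1$.
\item[(b)] If $X$ is compact and nonempty, the action is minimal and $\Gamma$
is not amenable, then $C(X)\rtimes_r\Gamma$ is a Kirchberg algebra that
satisfies the UCT.
\end{itemize}
\end{theorem}
\begin{rem}
Part (a) applies to all free actions of amenable groups on such spaces. The
conclusion of (b) was obtained in \cite{GGKN} for a large class of groups,
defined by means of paradoxical towers, and there topological freeness suffices
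and the dimension is unrestricted. Part (b) imposes no condition on the
nonamenable group.
\end{rem}
\begin{proof}
The transformation groupoid is principal and amenable, so (a) follows from
Theorem \ref{th_main}. In (b), the crossed product is unital, separable and
nuclear, and it is simple because the action is free and minimal. A tracial
state would restrict to an invariant probability measure, which an amenable
action of a nonamenable group does not have. A simple separable algebra with
finite nuclear dimension and no nontrivial trace is purely infinite
\cite[Theorem 5.4]{WZ}. The UCT holds for every separable nuclear algebra with a
Cartan subalgebra \cite{BaLi}.
\end{proof}

\subsection{Band matrices}
Let $\Lambda$ be a metric space of bounded geometry with property A, such as a
relatively separated set of nodes in a Euclidean space. The norm closure of the
bounded band matrices on $\ell^2(\Lambda)$ is the uniform Roe algebra of
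$\Lambda$. It is the reduced algebra of an amenable principal \'etale groupoid
over the Stone--\v Cech compactification of $\Lambda$; see \cite{STY} and
\cite[Proposition 10.29]{Roe}. Theorem \ref{th_zero} requires no countability,
so it applies and recovers the bound of \cite{GLZZ}. In this case every subset
of $\Lambda$ determines a clopen set, and arbitrary choices are allowed in the
construction. The role of Section \ref{sec_small} is to make those choices
continuously on any totally disconnected unit space.

\end{document}
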